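\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CR}{\mathcal R}
\newcommand{\SE}{\mathsf E}
\newcommand{\om}{\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ii}{{\rm i}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sp}{{\rm Sp}(2n,\R)}
\newcommand{\spn}{{\rm sp}(2n,\R)}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
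\numberwithin{equation}{section}

\begin{document}

\title[Almost reducibility and the Brjuno condition]{Almost reducibility, growth of Sobolev norms and sharpness of the Brjuno condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the $n$-dimensional quantum harmonic oscillator with a small analytic time quasi-periodic quadratic perturbation. For Brjuno frequencies we prove that the equation is almost reducible. If it is non-reducible and has zero Lyapunov exponent, then the $\CH^s$-norms of its solutions are $o(t^{(2n-1)s})$, and this rate is optimal. We then show that the arithmetic condition is sharp for three or more frequencies. The Brjuno condition requires a certain sequence to be in $\ell^1$, and $\ell^1$ cannot be replaced by any $\ell^p$, $p>1$, nor by any larger Orlicz class. In particular, there are frequencies with subexponential small divisors for which arbitrarily small analytic perturbations of the 1D oscillator are not almost reducible and produce exponential growth.

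\medskip
\noindent{\bf Keywords:} quantum harmonic oscillator; almost reducibility; Brjuno condition; non-uniform hyperbolicity; growth of Sobolev norms

\medskip
\noindent{\bf MSC 2020:} 35Q41, 37C55, 37C60, 37J40
\end{abstract}

\maketitle

\section{Introduction and main results}

For a quadratic quantum Hamiltonian, the transfer of energy to high modes is decided by a linear ordinary differential equation. We study the equation
\begin{equation}\label{eq}
\ii\partial_t\psi=(\mathcal J+\mathcal P(t))\psi,\qquad \psi(t)\in L^2(\R^n),
\end{equation}
under the following assumptions.
\begin{itemize}
\item $\mathcal J=\frac12\sum_{i=1}^n\nu_i(-\partial_{x_i}^2+x_i^2)$ with $\nu_i>0$. Its classical vector field is $A_0=\bigoplus_i\nu_iJ$, where $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.
\item $\mathcal P(t)$ is the Weyl quantization of the real quadratic form with vector field $P(t\om)$. Here $\om\in\R^d$ is rationally independent, and $P:\T^d=(\R/2\pi\Z)^d\to\spn$ is analytic, with $|P|_r:=\sup_{|{\rm Im}\,\theta|_\infty<r}\|P(\theta)\|<\infty$.
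\end{itemize}
Solutions are measured by $\|\psi\|_{\CH^s}=\|(-\Delta+|x|^2)^{s/2}\psi\|_{L^2}$, $s>0$. With $|k|=\sum|k_i|$, the small divisors are measured by
$$\Psi_\om(N)=\max\big\{1,\ |\la k,\om\ra|^{-1}:\ k\in\Z^d,\ 0<|k|\le N\big\},\qquad b_j(\om)=2^{-j}\ln\Psi_\om(2^j),\quad j\geq1 .$$
The {\it Brjuno condition} is $\sum_jb_j(\om)<\infty$. It is weaker than the Diophantine condition and stronger than the {\it R\"ussmann condition} $b_j(\om)\to0$, which says that the small divisors are subexponential.

Our starting point is the work of Liang--Zhao--Zhou \cite{LZZ}. For $n=1$, Diophantine $\om$ and small $P$, they proved that Eq.~(\ref{eq}) is almost reducible. When it is non-reducible they obtained $\|\psi(t)\|_{\CH^s}=o(t^s)$ for $\psi(0)\in\CH^{s+2}$, and they showed that this bound is optimal. We find the optimal bound in every dimension, and we determine how far the condition on the size of the small divisors can be relaxed.

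\subsection{Almost reducibility}

Let $(\om,A)$ denote the linear system $\dot z=A(\theta+t\om)z$. Let $\Phi(t,\theta)$ be its fundamental solution. Its Lyapunov exponent $L$ is the almost sure limit of $t^{-1}\ln\|\Phi(t,\theta)\|$. A continuous map $B:2\T^d\to\Sp$ {\it conjugates} $A$ to $A'$ if $\partial_\om B=AB-BA'$. Its Metaplectic representation then conjugates the two quantum equations (Section~\ref{sec2}).

We call Eq.~(\ref{eq}) {\it reducible} if $A_0+P$ is conjugated to a constant. We call it {\it almost reducible} if $A_0+P$ is conjugated to $\tilde A_j+P_j$, $j\ge1$, with $\{\tilde A_j\}$ a bounded sequence of constants and $P_j\to0$ uniformly. This is the property established in \cite{LZZ}.

\begin{Theorem}\label{thm1}
Let $n,d\ge1$, $r>0$, and let $\om$ be Brjuno. There is $\varepsilon_*=\varepsilon_*(\om,r,A_0)>0$ such that Eq.~(\ref{eq}) is almost reducible, by analytic conjugations, whenever $|P|_r<\varepsilon_*$.
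\end{Theorem}

For Diophantine frequencies, almost reducibility of the classical system is due to Eliasson \cite{E92,E01} and Chavaudret \cite{C}. For Brjuno frequencies and $n=1$ it is due to Chatal--Chavaudret \cite{CC}.

\subsection{Growth of Sobolev norm}

Bambusi--Gr\'ebert--Maspero--Robert \cite{BGMR} proved that Eq.~(\ref{eq}) is reducible for most $\om$. Liang--Luo--Zhao \cite{LLZ} classified the growth rates of reducible equations in every dimension. Without linear terms, the fastest polynomial rate is $t^{(2n-1)s}$. For perturbations that decay in time, many other rates are constructed in \cite{LZ}. The next theorem does not assume reducibility.

\begin{Theorem}\label{thm2}
Under the assumptions of Theorem~\ref{thm1}, let $L$ be the Lyapunov exponent of $(\om,A_0+P)$, and let $0\ne\psi(0)\in\CH^s$. Then $t^{-1}\ln\|\psi(t)\|_{\CH^s}\to sL$. If $L=0$, exactly one of the following holds as $t\to+\infty$.
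\begin{enumerate}
\item $A_0+P$ is conjugated to a nilpotent constant with a single Jordan block, and $\|\psi(t)\|_{\CH^s}\asymp t^{(2n-1)s}$.
\item $\|\psi(t)\|_{\CH^s}=o(t^{(2n-1)s})$.
\end{enumerate}
If $n=1$ and Eq.~(\ref{eq}) is non-reducible, then $L=0$, and hence $\|\psi(t)\|_{\CH^s}=o(t^s)$.
\end{Theorem}

\begin{Theorem}\label{thm3}
Let $n\geq1$, $d\ge2$, let $\om$ be rationally independent, and let $0<f(t)=o(t^{(2n-1)s})$. For all $r,\varepsilon>0$ there is $P$ with $|P|_r<\varepsilon$ such that Eq.~(\ref{eq}) is non-reducible, $L=0$, and every non-zero solution in $\CH^s$ satisfies
$$\limsup_{t\to+\infty}\frac{\|\psi(t)\|_{\CH^s}}{f(t)}=\infty,\qquad\liminf_{t\to+\infty}\|\psi(t)\|_{\CH^s}<\infty .$$
\end{Theorem}

\subsection{Sharpness of the Brjuno condition}

For $n=1$ and $d=2$, Hou--You \cite{HY} proved local almost reducibility with no arithmetic condition. Whether this is possible for $d>2$ is stated as open in \cite{CC}. A similar gap exists for reducibility with a non-resonant rotation number, where the Brjuno condition is sufficient and the R\"ussmann condition is necessary \cite{BCL}. Bourgain \cite{B} showed that, for discrete operators with two frequencies, the smallness threshold cannot be uniform in the frequency. In his examples the frequency is chosen after the size of the potential.

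Our main result is that the threshold can be zero for a fixed frequency which barely fails the Brjuno condition. Let $\phi:[0,\infty)\to[0,\infty)$ be convex and strictly increasing, with $\phi(0)=0$, and put
$$\CB_\phi(\om)=\sum_j\phi(b_j(\om)),\qquad S_V=\begin{pmatrix}0&1\\V&0\end{pmatrix}.$$

\begin{Theorem}\label{thm4}
Let $d\ge3$ and $\phi'(0)=0$. There is a dense set of $\om\in\R^d$ with $\CB_\phi(\om)<\infty$ for which the following holds for all $r,\varepsilon>0$.
\begin{enumerate}
\item There is a real trigonometric polynomial $V$ with $|V|_r<\varepsilon$ such that $(\om,S_V)$ has a positive Lyapunov exponent and is not uniformly hyperbolic.
\item For $n=1$ there is a trigonometric polynomial $P$ with $|P|_r<\varepsilon$ such that Eq.~(\ref{eq}) is not almost reducible, hence non-reducible, and all its non-zero solutions in $\CH^s$ grow exponentially.
\end{enumerate}
\end{Theorem}

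If $\phi'(0)>0$, then $\CB_\phi<\infty$ is the Brjuno condition. So for $d\ge3$, {\it the condition $\CB_\phi(\om)<\infty$ suffices for Theorem~\ref{thm1}, or for Theorem~\ref{thm2}, if and only if it is the Brjuno condition.} Taking $\phi(x)=x/\ln(1/x)$ near $0$ gives counterexamples with $(b_j(\om))\in\ell^p$ for all $p>1$. In particular the R\"ussmann condition is not sufficient. This is the sense in which the Brjuno condition is sharp. We do not claim that every individual non-Brjuno frequency is a counterexample.

\subsection{Ideas of proof}

Theorem~\ref{thm1} rests on Eliasson's cancellation of resonances. Under the Brjuno condition one cannot afford the analytic norm of the rotations that cancel them. We absorb these rotations into the norm, which is a variant of the device in \cite{C,CC} of returning to the original frame after each step. For Theorem~\ref{thm2}, the point is that a resonant step splits the constant part into two blocks, and this suppresses the term of degree $2n-1$ in its exponential. Theorem~\ref{thm3} follows from a Baire category form of the Anosov--Katok argument of \cite{LZZ}; compare also \cite{E92}.

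For Theorem~\ref{thm4} we follow the width of analyticity of a positive solution of $\partial_\om^2u=Vu$. We move $\om$ to a distance about $e^{-\beta N}$ from a periodic frequency whose resonance lattice has rank two, and we perturb $V$ slightly. The width then drops by about $2\beta$, while $\CB_\phi$ increases only by about $\phi(2\beta)=o(\beta)$.

The difficulty is to prove that successive losses add up. Each loss is certified by uniform hyperbolicity on a complex torus just beyond the new width. This hyperbolicity forces a lower bound on a resonant Fourier coefficient at every large scale, and the lower bound produces the next loss. After $O(1/\beta)$ steps the width is $O(\beta)$. One more resonance then creates a large-coupling problem on the real torus, which we treat by complexifying the phase, in the spirit of Sorets--Spencer \cite{SS}. Non-resonant modes are removed by a fixed point argument as in \cite{HY}, leaving a remainder of the kind found by Neishtadt \cite{N}.

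\subsection{Notations}

\begin{enumerate}
\item $\hat f(k)$ are the Fourier coefficients of $f$, and $\la f\ra=\hat f(0)$. The matrices $E_{12}$ and $E_{21}$ are the elementary $2\times2$ matrices.
\item $\om\in{\rm DC}(\gamma,\tau)$ means $|\la k,\om\ra|\ge\gamma|k|^{-\tau}$ for all $k\neq0$.
\item A traceless $2\times2$ system, real or complex, is {\it uniformly hyperbolic} (UH) if it has an exponential dichotomy on $\R$ along every orbit, with uniform constants. This property is open in $(\om,A)\in\R^d\times C^0$, with locally uniform constants.
\item We use the {\it roughness theorem} \cite{Co}. A dichotomy with bound $Ke^{-a|t|}$ persists, with the same rank, under perturbations of size at most $ca/K^2$, where $c$ is an absolute constant. The new constants depend only on $K$ and $a$.
\end{enumerate}
Other notations are local to Sections~\ref{sec3}--\ref{sec4} or to Section~\ref{sec5}.

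\subsection{Description of the rest of the paper}

Section~\ref{sec2} reduces the quantum problem to the classical one. Theorem~\ref{thm1} is proved in Section~\ref{sec3}, and Theorems~\ref{thm2} and \ref{thm3} in Section~\ref{sec4}. Section~\ref{sec5}, which is independent of Sections~\ref{sec3} and \ref{sec4}, proves Theorem~\ref{thm4}. Three lemmas used there are proved in the appendices.

\section{Metaplectic representation and Sobolev norm}\label{sec2}

Let $\CM$ be the Metaplectic representation of $\Sp$, which is defined up to sign \cite[Chapter~4]{F}. The solution of Eq.~(\ref{eq}) is $\psi(t)=\CM(\Phi(t,0))\psi(0)$, where $\Phi$ is the fundamental solution of $(\om,A_0+P)$. Hence a conjugation $B$ of classical systems gives the unitary conjugation $\CM(B(t\om))$ of quantum equations. Estimates of the following kind are due to \cite{LLZ}. They are the reason why no derivatives are lost in Theorem~\ref{thm2}.

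\begin{lemma}\label{meta}
For $0\ne u\in\CH^s$ there is $C$ such that $C^{-1}\|S\|^s\le\|\CM(S)u\|_{\CH^s}\le C\|S\|^s$ for all $S\in\Sp$.
\end{lemma}

\begin{proof}
Write $S=O_1\,{\rm diag}(D,D^{-1})\,O_2$, with $O_1,O_2$ orthogonal and symplectic, and $D$ diagonal with entries $\|S\|=D_1\ge\dots\ge D_n\ge1$. The operators $\CM(O_i)$ commute with $-\Delta+|x|^2$. The middle factor acts by $v\mapsto(\det D)^{-1/2}v(D^{-1}x)$. Since $\|v\|_{\CH^s}\asymp\|v\|_{L^2}+\||x|^sv\|_{L^2}+\||\xi|^s\hat v\|_{L^2}$, we get the upper bound. We also get the lower bound $c\,D_1^s\,\||x_1|^s\CM(O_2)u\|_{L^2}$. The last norm is a positive continuous function of $O_2$ on a compact group.
\end{proof}

So it is enough to estimate $\|\Phi(t,0)\|$.

\section{Almost reducibility -- Proof of Theorem \ref{thm1}}\label{sec3}

Put $m=2n$. The symbol $C_m$ denotes constants depending only on $m$. Given $p$, $q$ and $N_0$, with $N_0$ a power of $2$, fix a power of two $Q\ge\max\{2q,(10m)^{m+1}\}$ and define
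$$N_{j+1}=QN_j,\quad\Gamma_0=N_0,\quad\eta_j^{-1}=\Gamma_jN_{j+1}\Psi_\om(N_{j+1}),\quad\Gamma_{j+1}=\eta_j^{-q},\quad\varepsilon_j=\Gamma_{j+1}^{-p}.$$

\begin{prop}\label{kam}
There is $q=q(m)$ with the following property. Let $\om$ be Brjuno, let $p\ge10m$, let $N_0$ be large, and then let $|P|_r$ be small. There are analytic maps $B_0=I$, $B_{j+1}=B_jR_je^{Y_j}$ from $2\T^d$ to $\Sp$, and constants $A_j,A_j'\in\spn$, such that $B_j$ conjugates $A_0+P$ to $A_j+F_j$ and, on the real torus,
$$\|B_j^{\pm1}\|,\ \|A_j\|\le\Gamma_j,\qquad\|F_j\|\le\varepsilon_j,\qquad\|Y_j\|,\ \|A_{j+1}-A_j'\|\le\varepsilon_j^{1/2}.$$
The spectra of the $A_j$ are uniformly bounded. Either $R_j=I$ and $A'_j=A_j$, or (resonant step) $A_j'$ commutes with a projector $\Pi\ne0,I$ such that $\|\Pi\|\le\Gamma_{j+1}$.
\end{prop}

\begin{proof}
Let $r_0=r/2$ and $r_{j+1}=r_j-\sigma_j$, with $\sigma_j=N_j^{-1}\ln(1/\varepsilon_{j+1})$. The numbers $x_j=N_j^{-1}\ln\Gamma_j$ satisfy
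$$x_{j+1}\le \tfrac12x_j+qN_{j+1}^{-1}\ln\big(N_{j+1}\Psi_\om(N_{j+1})\big),\qquad\sigma_j=pQ^2x_{j+2}.$$
By the Brjuno condition, $\sum\sigma_j\to0$ as $N_0\to\infty$. So we may assume $r_j\ge r/4$ for all $j$.

\smallskip\noindent{\bf Step 1.} Adapted norms.
At stage $j$ we have a decomposition $\C^m=\bigoplus\SE_\chi$, indexed by $\chi\in\frac12\Z^d/\Z^d$, with projectors $\pi_\chi$. The $\SE_\chi$ are stable under complex conjugation and mutually symplectically orthogonal. A matrix function with modes $k\in\frac12\Z^d$ is {\it adapted} if $\hat F(k)\SE_\chi\subset\SE_{\chi+k}$ for all $k,\chi$. We also have invertible matrices $T(y)$, $y\in\R^d$, with $T(0)=I$. They define the submultiplicative norms
$$|X|_y=\|T(y)XT(y)^{-1}\|,\qquad\|F\|_{T,r_j}=\sup_{|y|_\infty\le r_j}\sum_k|\hat F(k)|_y\,e^{\la k,y\ra}.$$
The inductive hypothesis is that $A_j$ and $F_j$ are adapted and that, for $|y|_\infty,|y'|_\infty\le r_j$,
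\begin{equation}\label{ind}
|A_j|_y,\ |\pi_\chi|_y\le\Gamma_j,\qquad\|T(y)T(y')^{-1}\|\le\Gamma_je^{N_j|y-y'|_\infty},\qquad\|F_j\|_{T,r_j}\le\varepsilon_j .
\end{equation}
It holds for $j=0$ with $\SE_0=\C^m$ and $T=I$. By the Cayley--Hamilton theorem, an invertible operator $Z$ on any normed space of dimension $l$ satisfies
\begin{equation}\label{CHam}
\|Z^{-1}\|\le2^l\|Z\|^{l-1}/|\det Z|.
\end{equation}

\smallskip\noindent{\bf Step 2.} Cancellation of resonances.
Split each $\SE_\chi$ into sums of generalized eigenspaces of $A_j$, according to the imaginary part $\xi$ of the eigenvalues. We get at most $m$ non-zero spaces $\SE_a$, $a=(\xi_a,\chi_a)$. Put $a^*=(-\xi_a,\chi_a)$. Then $\overline{\SE_a}=\SE_{a^*}$, and $\SE_a$ is symplectically orthogonal to $\SE_b$ unless $b=a^*$.

Let $\CG(N)$ be the graph with an edge from $a$ to $b$, labelled $k$, whenever
$$k\in\chi_a-\chi_b,\qquad|k|\le N,\qquad|\xi_a-\xi_b-\la k,\om\ra|<\eta_j .$$
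For some $N=(10m)^iN_j$ with $0\le i<m$, the graphs $\CG(N)$ and $\CG(10mN)$ have the same components. The labels along a simple cycle of $\CG(10mN)$ add up to some $k\in\Z^d$ with $|k|\le N_{j+1}$ and $|\la k,\om\ra|<m\eta_j$. Hence $k=0$. So there are vectors $k_a$, unique up to a constant on each component, such that every edge of $\CG(10mN)$ from $a$ to $b$ has label $k_a-k_b$.

The involution $*$ preserves the graph and changes the sign of the labels. On a component invariant under $*$, the sum $k_a+k_{a^*}$ is therefore constant, and we normalize it to $0$. Then $2k_a=k_a-k_{a^*}\in\Z^d$. For two components exchanged by $*$, we put $k_a=k_{a^*}=0$ for one vertex $a$. In all cases
$$k_a\in\tfrac12\Z^d,\qquad k_{a^*}=-k_a,\qquad|k_a|\le mN .$$

Let $R_j(\theta)$ be multiplication by $e^{\ii\la k_a,\theta\ra}$ on $\SE_a$. It is real and symplectic. Write $R_j=\sum_\kappa e^{\ii\la\kappa,\theta\ra}\Pi_\kappa$, where $\kappa$ runs over the values of $k_a$. If $R_j\ne I$, there are at least two values. The map $R_j$ conjugates $A_j+F_j$ to $A_j'+F'$, where
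$$A_j'=A_j-\sum_\kappa\ii\la\kappa,\om\ra\Pi_\kappa,\qquad F'=R_j^{-1}F_jR_j.$$
These are adapted to the new decomposition in which $\SE_a$ has index $\chi_a'=\chi_a-k_a$. The new imaginary parts $\xi_a'=\xi_a-\la k_a,\om\ra$ satisfy $\max|\xi_a'|\le\max|\xi_a|+m\eta_j$, and
\begin{equation}\label{nonres}
|\xi_a'-\xi_b'-\la k,\om\ra|\ge\eta_j\qquad\text{for }k\in\chi_a'-\chi_b',\quad0<|k|\le8mN.
\end{equation}
Indeed, otherwise $k+k_a-k_b$ would label an edge of $\CG(10mN)$ from $a$ to $b$, which forces $k=0$.

Inside one $\SE_\chi$, eigenvalues with different $k_a$ are $\eta_j$-separated. A contour integral and (\ref{CHam}) give $|\pi_\chi\Pi_\kappa|_y\le\eta_j^{-C_m}$. Put $T'(y)=T(y)R_j(-\ii y)$. Matrices that commute with $R_j$ have the same norms for $T$ and $T'$, and $|\Pi_\kappa X\Pi_{\kappa'}|'_y=e^{\la\kappa-\kappa',y\ra}|\Pi_\kappa X\Pi_{\kappa'}|_y$. This factor cancels the shift of Fourier modes in $F'$. So for some $\Theta=\eta_j^{-C_m}$, the new norms of $A_j'$ and of the new projectors are at most $\Theta$, and
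$$\sum_\kappa|\Pi_\kappa|_y\le\Theta,\qquad\|F'\|_{T',r_j}\le\Theta^2\varepsilon_j,\qquad\|T'(y)T'(y')^{-1}\|\le\Theta^2e^{2mN|y-y'|_\infty}.$$

\smallskip\noindent{\bf Step 3.} Elimination of low modes.
Let $\mathsf P$ be the projection on the modes $0<|k|\le8mN$. Let $\CL Y=\partial_\om Y-[A_j',Y]$ act on adapted $\spn$-valued functions $Y=\mathsf PY$. By (\ref{nonres}) and (\ref{CHam}), after increasing $C_m$, both $\CL^{-1}$ and $\partial_\om$ have norm at most $\Theta$ on this space. Choose $q$ so that $\Gamma_{j+1}\ge\Theta^4$.

The map $e^Y$ conjugates $A_j'+F'$ to $A_j'+F''$, with $F''=F'-\CL Y+\mathcal N(Y)$ and $\mathcal N(0)=0$. On the ball $\|Y\|_{T',r_j}\le2\Theta^3\varepsilon_j$, the Lipschitz constant of $\mathcal N$ is $O(\Theta^4\varepsilon_j)$. So $Y=\CL^{-1}\mathsf P(F'+\mathcal N(Y))$ has a solution $Y_j$ in this ball. For it, $\mathsf PF''=0$ and $\|F''\|_{T',r_j}\le2\Theta^2\varepsilon_j$.

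Put $A_{j+1}=A_j'+\la F''\ra$ and $F_{j+1}=F''-\la F''\ra$. For a mode $k$ with sign vector $e\in\{\pm1\}^d$, compare the norms at $y$ and at $y+\sigma_je$. Since only modes $|k|>8mN$ remain, this gives
$$\|F_{j+1}\|_{T',r_{j+1}}\le2^d\,\Theta^4e^{4mN\sigma_j}\,e^{-8mN\sigma_j}\cdot2\Theta^2\varepsilon_j\le\varepsilon_{j+1}.$$
Thus (\ref{ind}) holds at stage $j+1$, and $y=0$ gives the estimates on the real torus. Finally, the passage from $A_j$ to $A_j'$ keeps the real parts of the eigenvalues. The passage from $A_j'$ to $A_{j+1}$ moves the spectrum by $O(\Gamma_{j+1}\varepsilon_j^{1/2m})$. These numbers and the $\eta_j$ are summable, so the spectra are bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
It remains to make the constants bounded. With the Hilbert--Schmidt norm, consider on $\spn$ the isospectral flow $\dot A=-[H,A]$, where $H=[A,A^T]/|A|^2$. It satisfies $\frac d{dt}|A|^2=-2|H|^2|A|^2$ and $|H|\le2$. A normal nilpotent matrix is zero. By compactness, $|H|\ge1/C_m$ as long as $|A|$ exceeds $C_m$ times the spectral radius. So $A_j$ is conjugated to a bounded $\tilde A_j$ by a symplectic matrix of norm at most $\Gamma_j^{C_m}$. For large $p$ we have $\Gamma_j^{2C_m}\varepsilon_j\to0$.
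\end{proof}

\section{Growth of Sobolev norm -- Proof of Theorems \ref{thm2} and \ref{thm3}}\label{sec4}

\subsection{The upper bound}

Put $T_j=\Gamma_{j+1}^{10m}$. Then $\varepsilon_j=T_j^{-p/10m}$, and we take $p$ large in terms of $m$. Let $\alpha_j$ be the largest real part of an eigenvalue of $A_j$.

\begin{lemma}\label{LE}
For every $\theta$, $t^{-1}\ln\|\Phi(t,\theta)\|\to L$. Moreover $|L-\alpha_j|\le1/T_j$.
\end{lemma}

\begin{proof}
Let $c_+=\alpha_j+1/T_j$. Choose $c_-\in(\alpha_j-1/T_j,\alpha_j)$ at distance at least $1/(4mT_j)$ from the real parts of all eigenvalues. By contour integration and (\ref{CHam}), the systems $A_j-c_\pm$ have dichotomies with $K,a^{-1}\le T_j^{C_m}$. These persist when $F_j(\theta+t\om)$ is added. For $c_+$ all solutions decay, and for $c_-$ some solution grows. So all limit points of $t^{-1}\ln\|\Phi(t,\theta)\|$ lie in $[c_-,c_+]$, for every $\theta$ and every $j$.
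\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The first assertion follows from Lemmas~\ref{meta} and \ref{LE}.

If only finitely many steps are resonant, then $B_j$ and $A_j$ converge, and $A_0+P$ is conjugated to a constant. This happens if $n=1$ and $L>0$. Indeed, $A_j$ then has real eigenvalues for large $j$, so the graph in Step~2 has one vertex and $R_j=I$. If the system is reducible and $L=0$, then $\|\Phi(t,0)\|\asymp t^{l-1}$, where $l$ is the size of the largest Jordan block. If $l=m$ the constant is nilpotent, because its trace is zero.

It remains to prove $\|\Phi(t,0)\|=o(t^{m-1})$ when $L=0$ and infinitely many steps are resonant. Let $\lambda_1,\dots,\lambda_m$ be the eigenvalues of $A_j$, and let $\Delta_j$ be the diameter of this set. Newton's interpolation formula reads
$$e^{tA_j}=\sum_{l=0}^{m-1}c_l(t)\prod_{i\le l}(A_j-\lambda_i),$$
where $c_l(t)$ is the divided difference of $\lambda\mapsto e^{t\lambda}$ at $\lambda_1,\dots,\lambda_{l+1}$. Since $\alpha_j\le1/T_j$, the Hermite--Genocchi formula and the recursion for divided differences give
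$$|c_l(t)|\le3t^l,\qquad\Delta_j|c_{m-1}(t)|\le6t^{m-2},\qquad0\le t\le T_j.$$
In particular $\|e^{tA_j}\|\le T_j^{C_m}$ on this interval. Duhamel's formula then gives
$$\Phi(t,0)=B_j(t\om)e^{tA_j}B_j(0)^{-1}+O(1),\qquad0\le t\le T_j .$$
Let $T_{j-1}\le t\le T_j$, so that $\Gamma_j\le t^{1/10m}$. The terms with $l\le m-2$ contribute $O(\Gamma_j^mt^{m-2})=o(t^{m-1})$. If $\Delta_j\ge T_{j-1}^{-1/2}$, the last term contributes $O(\Gamma_j^{m+1}t^{m-3/2})=o(t^{m-1})$.

Suppose that $\Delta_j<T_{j-1}^{-1/2}$. As the trace is zero, all eigenvalues have modulus at most $T_{j-1}^{-1/2}$. Therefore
\begin{equation}\label{top}
\|\Phi(t,0)\|\le\big(3\|B_j(t\om)A_j^{m-1}B_j(0)^{-1}\|+o(1)\big)\,t^{m-1}.
\end{equation}
Let $i<j$ be the last resonant step. Then $i\to\infty$ with $j$, and
$$\|B_j^{\pm1}\|\le2\Gamma_{i+1},\qquad\|A_j-A_i'\|\le2\varepsilon_i^{1/2}.$$
So the eigenvalues of $A_i'$ have modulus at most $2T_i^{-1/2}$. The range and the kernel of $\Pi$ are invariant under $A_i'$ and have dimension at most $m-1$. The Cayley--Hamilton theorem on each of them gives $\|(A_i')^{m-1}\|=O(\Gamma_{i+1}^mT_i^{-1/2})$. The same bound follows for $A_j^{m-1}$. The norm on the right of (\ref{top}) is thus $O(\Gamma_{i+1}^{m+2}T_i^{-1/2})=o(1)$.
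\end{proof}

\subsection{Oscillatory growth}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $\CC$ be the set of all $(\partial_\om B)B^{-1}$, where $B:\T^d\to\Sp$ is a trigonometric polynomial. Let $\overline\CC$ be its closure for $|\cdot|_r$. Both sets are invariant under conjugation by such maps $B$. As $\{\la k,\om\ra\}$ is dense in $\R$, the set $\overline\CC$ contains all constants conjugate to some $\bigoplus\xi_iJ$. These are all the generators of bounded one-parameter groups, and $A_0$ is one of them.

The irreducible representation of ${\rm SL}(2,\R)$ of dimension $2n$ is symplectic. So $\overline\CC$ contains the images of $aE_{12}-bE_{21}$ for $a,b>0$. Letting $b\to0$, it contains $aZ$, where $Z$ is the image of $E_{12}$, a single nilpotent Jordan block.

Put $h=\max\{1,f^{1/s}\}=o(t^{2n-1})$. For $l\geq1$ consider the open subsets of $\overline\CC$
$$\{A:\ \exists\, t>l,\ \|\Phi(t,0)\|>l\,h(t)\},\qquad\{A:\ \exists\, t>l,\ \sup_\theta\|\Phi(t,\theta)\|<2\}.$$
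The first contains $(\partial_\om B)B^{-1}+aBZB^{-1}$ for all $B$ and all $a>0$. The second contains $\CC$, by recurrence of $t\om$. So both are dense. By Baire's theorem, some $A$ with $|A-A_0|_r<\varepsilon$ belongs to all of them. For this $A$, subadditivity gives $L=0$, and Lemma~\ref{meta} gives the two limits. It is non-reducible, because the exponential of a constant matrix either is bounded for $t\ge0$ or tends to infinity.
\end{proof}

\section{Concrete construction beyond the Brjuno condition -- Proof of Theorem \ref{thm4}}\label{sec5}

\subsection{General scheme}

Fix $r\ge1$. Until Section~\ref{sec56}, frequencies have the form $\om=(\alpha_1,\alpha_2,1)$ with $\alpha_i\in(0,1)$. For $y\in\R^2$ let $\T_y=\T^3-\ii(y_1,y_2,0)$. On this torus $|e^{\ii\la k,\theta\ra}|=e^{k_1y_1+k_2y_2}$. For $\rho>0$ put $\sigma=\rho+2r$ and
$$\ell(k)=\rho|k_1|+\sigma|k_2|+\sigma|\la k,\om\ra|,\qquad\|f\|_{\rho,\om}=\sum_k|\hat f(k)|e^{\ell(k)},\qquad\|f\|_0=\sum_k|\hat f(k)|.$$
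These are Banach algebra norms, and $\rho|k|/2\le\ell(k)\le2\sigma|k|$. Lowering $\rho$ by $h$ lowers $\ell(k)$ by at least $h\max\{|k_1|+|k_2|,|k|/2\}$. A small change of $\om$ in the norm is compensated by a small decrease of $\rho$.

\begin{Definition}
Let $0<\rho\le2r$ and $\kappa>0$. A pair $(\om,V)$, with $\om$ Diophantine and $V$ a real trigonometric polynomial, has {\bf type $(\rho,\kappa)$} if
\begin{itemize}
\item[(a)] there is a real $u$ with $\partial_\om^2u=Vu$ and $\|u^{\pm1}\|_{\rho',\om}<\infty$ for some $\rho'>\rho$;
\item[(b)] either $(\om,S_V)$ is UH on $\T_{(y,0)}$ for some $0<y\le\rho+\kappa$, or $V=0$ and $\rho=2r$.
\end{itemize}
\end{Definition}

In the next two propositions, $(\om,V)$ has type $(\rho,\kappa)$, and $M,\beta$ satisfy
\begin{equation}\label{param}
M\ge800r/\rho,\qquad100M\kappa\le\beta\le\rho .
\end{equation}
Given $\varepsilon>0$, we call $\om^+$ an {\it $\varepsilon$-successor} of $\om$ if it is Diophantine and
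$$|\om^+-\om|<\varepsilon,\qquad\CB_\phi(\om^+)<\CB_\phi(\om)+\phi(2\beta)+\varepsilon .$$

\begin{prop}\label{loss}
Let $\rho\ge4\beta$ and $\varepsilon>0$. There is a pair $(\om^+,V^+)$ of type $(\rho-2\beta-\kappa,\,4M\kappa)$ such that $\om^+$ is an $\varepsilon$-successor of $\om$ and $|V^+-V|_r<\varepsilon$.
\end{prop}

\begin{prop}\label{last}
Let $\beta=\frac{11}{20}\rho$ and $\varepsilon>0$. There is an $\varepsilon$-successor $\om^+$ of $\om$ with the following property. For every rationally independent $\tilde\om$ close enough to $\om^+$, there is a real trigonometric polynomial $\tilde V$ with $|\tilde V-V|_r<\varepsilon$ such that, on the real torus, $(\tilde\om,S_{\tilde V})$ has a positive Lyapunov exponent and is not UH.
\end{prop}

The proofs use the following three lemmas, which are proved in the appendices.

\begin{lemma}\label{newton}
Let $\om\in{\rm DC}(\gamma,\tau)$, $\gamma\le1$, $0<h<\rho$, and let $\bar\om$ be any frequency. Let $V,v,f$ be real, with $\partial_\om^2v=(V-f)v$ and $\|v^{\pm1}\|_{\rho,\bar\om}\le C_0$. There is $C=C(C_0,h,\tau)$ such that, if $\|f\|_{\rho,\bar\om}\le\gamma^2/C$, then there are $e\in\R$ and a real $u$ with
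$$\partial_\om^2u=(V+e)u,\qquad|e|\le2\|f\|_{\rho,\bar\om},\qquad\|u^{\pm1}\|_{\rho-h,\bar\om}\le2C_0 .$$
\end{lemma}

\begin{lemma}\label{model}
For every integer $\mu\ge1$ there are $a_1,a_2>0$ such that the system $S_{a_1e^{\ii x_1}+a_2e^{\ii x_2}}$ on $\T^2$, with frequency $(1,-\mu)$, is UH.
\end{lemma}

\begin{lemma}\label{weber}
Let $p(t)=2|\sin(t/2)|$. Consider
\begin{equation}\label{W}
\dot\xi=\big(S_{\lambda^2p(t)^2-\lambda\CE(t)}+F(t)\big)\xi,\qquad\sup_t\|F(t)\|\le\lambda^{-2}.
\end{equation}
The following hold as $\lambda\to\infty$, uniformly in the continuous functions $\CE$ and $F$.
\begin{itemize}
\item[(i)] If $|\CE|\le2\lambda^{1/2}$, all solutions have exponential growth rate at most $(4/\pi+o(1))\lambda$.
\item[(ii)] If $\CE$ takes values in a fixed compact subset of $\C\setminus\{1,3,5,\dots\}$ and $\dot\CE=O(1)$, some solution has exponential growth rate at least $(4/\pi-o(1))\lambda$.
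\item[(iii)] Let $F$ be real and $\lambda$ large. The mean angular velocity of real solutions is zero if $\CE\equiv-1/4$, and non-zero if $\CE\equiv5/4$.
\end{itemize}
\end{lemma}

\subsection{Resonant normal form}

We fix $\om,V,\rho,\kappa,M,\beta$ and an integer $\mu\ge3\sigma/\kappa$. Note that $\sigma\ge2\rho$ and $M\ge200\sigma/\rho$. Let $N\to\infty$ through the primes. All constants, including those in $O(\cdot)$, may depend on the fixed data but not on $N$.

Let $q_1=N$, let $q_2\in(N,2N)$ be prime, and let $p_i=\lceil q_i\alpha_i\rceil$. Put
$$\om^0=(p_1/q_1,\,p_2/q_2,\,1),\qquad k^{(1)}=(q_1,0,-p_1),\qquad k^{(2)}=(0,q_2,-p_2),$$
$$z_i=e^{\ii\la k^{(i)},\theta\ra},\qquad\delta=e^{-\beta N},\qquad\Lambda=\Z k^{(1)}+\Z k^{(2)},\qquad\CR=\Lambda\cup\{|k_1|+|k_2|\ge\delta^{-1/2}\}.$$
Then $\la k,\om^0\ra=0$ on $\Lambda$, and $|\la k,\om^0\ra|\ge1/(2N^2)$ off $\Lambda$. From now on the weight $\ell$ is formed with $\om^0$, and $\|\cdot\|=\|\cdot\|_{\rho,\om^0}$.

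\begin{lemma}\label{freq}
There are frequencies $\om'$ and $\om^+$ with the following properties.
\begin{enumerate}
\item $\om'=\om^0+O(N^{-9})$, and $\om'$ is Diophantine with constants independent of $N$.
\item $\la k^{(i)},\om^+\ra=\delta\eta_i$ with $\eta=(\eta_1,\eta_2)\to(1,-\mu)$, and $\om^+\in{\rm DC}(c\delta N^{-2},4)$.
\item $|\la k,\om^+\ra|\ge1/(4N^2)$ for $k\notin\CR$.
\item $\CB_\phi(\om^+)\le\CB_\phi(\om)+\phi(2\beta)+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a square of side $h$ in the plane of $(\alpha_1,\alpha_2)$. The condition $|\la k,\om\ra|<ch|k|^{-4}$ removes from it an area $O(ch^2|k|^{-4})$. So for a small absolute constant $c$, the square meets ${\rm DC}(ch,4)$. Choose $\om'$ in this way in the square of side $N^{-9}$ centred at $\om^0$. Choose $\om^+$ in the square of side $\delta N^{-2}$ centred at $\om^0+\delta(1/q_1,-\mu/q_2,0)$. This gives (2) and (3).

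Let $\om\in{\rm DC}(\gamma,\tau)$. Both new frequencies are $\om+O(1/N)$, so their divisors are at least $\frac\gamma2|k|^{-\tau}$ for $|k|\le c'N^{1/(\tau+1)}$. For larger $k$ we have $N=O(|k|^{\tau+1})$. This gives (1). Together with (3), it also gives a uniform Diophantine bound for $\om^+$ in the range $0<|k|<N$. By dominated convergence, $\sum_{2^j<N}\phi(b_j(\om^+))\to\CB_\phi(\om)$. By (2), $\sum_{2^j\ge N}b_j(\om^+)\le2\beta+o(1)$. Since $\phi$ is superadditive, (4) follows.
\end{proof}

So $\om^+$ is an $\varepsilon$-successor of $\om$ for large $N$. We write $\partial=\partial_{\om^+}$.

\begin{lemma}\label{NF}
For a function $W$ and a number $E$ with $\|W\|,|E|<N^{-9}$, there are a number $e(W)=O(1/N)$ and matrix functions $K(W,E)$, $g(W,E)$ such that
\begin{equation}\label{conj}
\partial K=S_{V+W+e(W)+E}\,K-K(E_{12}+g),\qquad\det K=1,\qquad\tr g=0.
\end{equation}
They are holomorphic in $(W,E)$, real for real $(W,E)$, and have the following properties.
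\begin{enumerate}
\item $\|K\|,\|1/K_{11}\|=O(1)$, $\ |\la K_{11}^2\ra|\ge1/2$, and $\|g\|=o(1)$.
\item All modes of $g$ lie in $\CR$, and $\la g(W,0)\ra=0$.
\item $\|\partial_Eg\|=O(1)$ and ${\rm Re}\,\partial_E\la g_{21}\ra\ge1/2$.
\item Let $\gamma_i(W)$ be the coefficient of $z_i$ in $g_{21}(W,0)$. Its derivative in the direction $\cos\la k^{(i)},\theta\ra$ has real part at least $1/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function in (a) solves the equation for $\om'$ up to an error $O(1/N)$. Lemma~\ref{newton} gives $e_0=O(1/N)$ and a real $u$ with $\partial_{\om'}^2u=(V+e_0)u$ and $\|u^{\pm1}\|_{\rho'',\om^0}=O(1)$, for a fixed $\rho''>\rho$. Normalize $\la u^{-2}\ra=1$, so that $\la u^2\ra\ge1$. Solve $\partial_{\om'}\chi=u^{-2}-1$ with $\la\chi\ra=0$, and put
$$B=\begin{pmatrix}u&0\\\partial_{\om'}u&1/u\end{pmatrix}\begin{pmatrix}1&\chi\\0&1\end{pmatrix}.$$
For the frequency $\om'$, the map $B$ conjugates $S_{V+e_0}$ to $E_{12}$. Let $\|h\|<N^{-8}$. For the frequency $\om^+$, the map $B$ conjugates $S_{V+e_0+h}$ to $E_{12}+f$, where
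$$f=hB^{-1}E_{21}B+B^{-1}\partial_{\om'-\om^+}B.$$
The last term is $O(N^{-9})$, and $(B^{-1}E_{21}B)_{21}=u^2$.

Let $\Pi$ be the projection on the modes in $\CR$. The map $I+Y$ conjugates $E_{12}+f$ to $E_{12}+g^*$ if
$$g^*=\Pi(f+fY-Yg^*),\qquad\partial Y-[E_{12},Y]=(1-\Pi)(f+fY-Yg^*).$$
Since $({\rm ad}\,E_{12})^3=0$, the operator $\partial-{\rm ad}\,E_{12}$ has an inverse of norm $O(N^6)$ on the modes outside $\CR$. The contraction principle gives a solution with
$$Y=O(N^{-2}),\qquad g^*=\Pi f+O(N^{-10}).$$
It is holomorphic in $h$ and real for real $h$. Replace $I+Y$ by $U=(I+Y)\det(I+Y)^{-1/2}$. As $\partial\ln\det(I+Y)=-\tr g^*$, this replaces $g^*$ by its traceless part, and the estimates persist. For $\|h\|\le N^{-8}/2$, Cauchy's estimate gives $dg^*=\Pi\,df+O(N^{-2})$.

We have $-\det(E_{12}+\la g^*\ra)=\la hu^2\ra+O(N^{-9})$. Let $\|W\|<2N^{-9}$. By Rouch\'e's theorem there is a unique $e_1(W)$ in the disc of radius $N^{-8}/4$ for which this determinant vanishes at $h=W+e_1$. It is holomorphic and $O(N^{-9})$. Let $(a,b)=(0,1)+O(N^{-9})$ be the first row of the nilpotent matrix $E_{12}+\la g^*(W+e_1)\ra$. This matrix equals $DE_{12}D^{-1}$, where $D=b^{-1/2}\left(\begin{smallmatrix}b&0\\-a&1\end{smallmatrix}\right)$. With $h=W+e_1(W)+E$, put
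$$e=e_0+e_1,\qquad K=BU(h)D,\qquad E_{12}+g=D^{-1}(E_{12}+g^*(h))D .$$
Then $K_{11}=u+o(1)$ and $\partial_E\la g_{21}\ra=\la u^2\ra+o(1)$, and (1)--(3) follow.

For $\|W\|<N^{-9}$ the differentials of $e_1$ and $D$ are $O(1)$. Let $\dot W=\cos\la k^{(i)},\theta\ra$, which has norm $e^{\ell(k^{(i)})}$. Up to $o(1)$, the derivative in (4) is the coefficient of $z_i$ in $(\dot W+\dot e)u^2$. As $\rho''>\rho$, the coefficient of $z_i$ in $u^2$ is $o(e^{-\ell(k^{(i)})})$. So the derivative is $\frac12\la u^2\ra+o(1)$.
\end{proof}

Every non-zero $k\in\CR$ has $\ell(k)\ge\rho N$, and $\ell(k)\ge2\rho N$ unless $k=\pm k^{(1)}$. For $k=j_1k^{(1)}+j_2k^{(2)}$ we have $\la k,\om^+\ra=O(\delta|j|)$ and $\ell(k)\ge\rho N|j|$. The other modes in $\CR$ have $|k|\ge\delta^{-1/2}$. Hence, at $E=0$,
\begin{equation}\label{g0}
\|g\|_0\le e^{-\rho N},\qquad\|\partial g\|_0=O(\delta e^{-\rho N}).
\end{equation}

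\subsection{Lower bounds on the resonant coefficients}

This is the central step. It shows that the obvious upper bounds for $\gamma_1$ and $\gamma_2$ are almost attained. Put $\vartheta=e^{3M\kappa N}$. By (\ref{param}), $\vartheta\le\delta^{-0.03}$.

\begin{prop}\label{lower}
For large $N$ there is a real trigonometric polynomial $W$ with $\|W\|+|W|_r\le2N^{-10}$ such that
$$\vartheta^{-1}\le|\gamma_1(W)|e^{\rho q_1}\le1,\qquad\vartheta^{-1}\le|\gamma_2(W)|e^{\sigma q_2}\le1 .$$
\end{prop}

\begin{proof}
The upper bounds follow from $\|g\|\le1$. Call a real trigonometric polynomial $W$ {\it admissible} if $\|W\|+|W|_r\le N^{-10}$. It suffices to find an admissible $W$ with
\begin{equation}\label{claim}
|\gamma_1(W)|\ge e^{-(\rho+M\kappa)N}.
\end{equation}
Indeed, let $t=e^{-\sigma q_2-2M\kappa N}$. By Lemma~\ref{NF}(4), we have $|\gamma_2|\ge t/8$ either at $W$ or at $W+t\cos\la k^{(2)},\theta\ra$. By Cauchy's estimate, the two values of $\gamma_1$ differ by $O(N^9e^{-(\rho+2M\kappa)N})$.

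If $V=0$ and $\rho=2r$, then Lemma~\ref{NF}(4) shows that $0$ or $e^{-(\rho+\kappa)N}\cos\la k^{(1)},\theta\ra$ satisfies (\ref{claim}). Both are admissible. So assume that $(\om,S_V)$ is UH on $\T_{(y,0)}$, with $0<y\le\rho+\kappa$. Suppose that, for infinitely many $N$, (\ref{claim}) fails for all admissible $W$. At $W=0$, $E=0$ put
$$S=S_{V+e},\qquad G=E_{12}+g,\qquad H=KGK^{-1},\qquad w=H_{12}=K_{11}^2+o(1),$$
$$c=\hat w(k^{(1)})/\la w\ra=O(e^{-\rho N}),\qquad\tilde H=(1-cz_1)H,\qquad\tilde w=\tilde H_{12}.$$
Then $\|\tilde H\|=O(1)$ and $|\la\tilde w\ra|\ge1/4$. We will show that a truncation of $\tilde H$ tends to zero on $\T_{(y,0)}$, which contradicts the last inequality.

\smallskip\noindent{\bf Step 1.} $\tilde H$ is almost invariant and almost nilpotent.
By (\ref{conj}), $\partial H-[S,H]=K(\partial g)K^{-1}$. Also $\det H=-g_{21}+\det g$, and $\|g_{21}\|_0\le2|\gamma_1(0)|+e^{-2\rho N}$. Put $R=\partial\tilde H-[S,\tilde H]$. Using (\ref{g0}) we get
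\begin{equation}\label{Rdet}
\|R\|_0=O(\delta e^{-\rho N}),\qquad\|\det\tilde H\|_0=O(e^{-(\rho+M\kappa)N}).
\end{equation}

\smallskip\noindent{\bf Step 2.} The Fourier series of $\tilde H$ has a gap.
Differentiate (\ref{conj}) in a direction $\dot W$, and put $Z=K^{-1}\dot K$. Then
$$\partial Z=[G,Z]+(\dot W+\dot e)K^{-1}E_{21}K-\dot g .$$
Multiplying by $G$ and taking the trace gives
\begin{equation}\label{trace}
(\dot W+\dot e)\,w=\dot g_{21}+\tr(g\dot g)+\partial\tr(GZ)-\tr(Z\,\partial g).
\end{equation}
By Cauchy's estimate, $\|Z\|,\|\dot g\|=O(N^9\|\dot W\|)$. By Lemma~\ref{NF}(2), $\la\dot g\ra=0$ and $\|\dot g\|_0\le e^{-\rho N}\|\dot g\|$. Together with (\ref{g0}) and $\beta\le\rho$, this shows that the last three terms of (\ref{trace}) have coefficients $O(N^9\delta e^{-\rho N}\|\dot W\|)$ at the modes $0$ and $k^{(1)}$. Multiply (\ref{trace}) by $1-cz_1$ and take the coefficient of $z_1$. The term with $\dot e$ disappears by the choice of $c$, and
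\begin{equation}\label{dgamma}
\widehat{\dot W\tilde w}(k^{(1)})=\dot\gamma_1+O(N^9\delta e^{-\rho N}\|\dot W\|).
\end{equation}

Take $\dot W=\cos\la l,\theta\ra$ or $\sin\la l,\theta\ra$, with $|l|\le20\kappa N/\rho$. Then $\|\dot W\|,|\dot W|_r\le e^{M\kappa N/5}$, so $t\dot W$ is admissible for real $|t|\le t_0=e^{-M\kappa N/4}$. On the complex disc of radius $t_0$, the function $\gamma_1(t\dot W)$ is bounded by $e^{-\rho N}$. Taylor's formula at $t=t_0e^{-M\kappa N/2}$ and the failure of (\ref{claim}) give $\dot\gamma_1=O(e^{-(\rho+M\kappa/4)N})$. By (\ref{dgamma}),
$$\hat{\tilde w}(k)=O(e^{-(\rho+6\kappa)N})\qquad\text{for }|k-k^{(1)}|\le20\kappa N/\rho .$$
The other entries of $\tilde H$ are given by
$$2\tilde H_{11}=R_{12}-\partial\tilde w,\qquad\tilde H_{21}=\partial\tilde H_{11}+(V+e)\tilde w-R_{11}.$$
So $\hat{\tilde H}(k)=O(N^2e^{-(\rho+6\kappa)N})$ for $|k-k^{(1)}|\le12\kappa N/\rho$.

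Let $d_V$ be the degree of $V$. Any other $k$ with $k_1\ge N-d_V$ satisfies
$$\ell(k)\ge\rho(N-2d_V)+\ell(k-k^{(1)})\ge(\rho+6\kappa)N-O(1).$$
If $|k_2|\ge N-d_V$, then $\ell(k)\ge2\rho N-O(1)$. Since $\|\tilde H\|=O(1)$, we conclude that
\begin{equation}\label{gap}
\sum_{k_1\ge N-d_V\ \text{or}\ |k_2|\ge N-d_V}|\hat{\tilde H}(k)|\le e^{-(\rho+5\kappa)N}.
\end{equation}

\smallskip\noindent{\bf Step 3.} Passage to the hyperbolic torus.
Let $H^-$ be the truncation of $\tilde H$ to the modes with $k_1<N$ and $|k_2|<N$. Put $R^-=\partial H^--[S,H^-]$. The commutator of this truncation with ${\rm ad}\,S$ involves only the coefficients in (\ref{gap}). With (\ref{Rdet}), this gives
$$\|R^-\|_0+\|\det H^-\|_0=O(e^{-(\rho+5\kappa)N}).$$
The norm $\|f\|_{[y]}=\sum|\hat f(k)|e^{k_1y}$ is submultiplicative and bounds $f$ on $\T_{(y,0)}$. The modes of $H^-$ and $R^-$ have $k_1<N+d_V$, so
$$\|H^-\|_{[y]}=O(e^{\kappa N}),\qquad\|R^-\|_{[y]}=O(e^{-4\kappa N}).$$
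For the same reason, the modes with $k_1\le N$ contribute $O(e^{-4\kappa N})$ to $\|\det H^-\|_{[y]}$. The remaining modes of $\det H^-$ have $N<k_1<2N$ and $|k_2|<2N$, so they lie outside $\CR$. Since $\partial\det H^-=-\tr(H^-R^-)$, Lemma~\ref{freq}(3) shows that they contribute $O(N^2e^{-3\kappa N})$. Thus $R^-\to0$ and $\det H^-\to0$ uniformly on $\T_{(y,0)}$.

As $\om^+\to\om$ and $e\to0$, the system $(\om^+,S)$ is UH on $\T_{(y,0)}$ with constants independent of $N$. Let $\pi^u,\pi^s$ be its projectors. The function $H^-$ is a bounded solution of $\partial H^--[S,H^-]=R^-$. Variation of constants, forwards for one block and backwards for the other, bounds $\pi^uH^-\pi^s$ and $\pi^sH^-\pi^u$ by $O(\sup|R^-|)$. Since $H^-$ is traceless, $H^-=b(\pi^u-\pi^s)+o(1)$ for a scalar function $b$. The remainder is off-diagonal, so $\det H^-=-b^2+o(1)$. Hence $H^-\to0$ uniformly on $\T_{(y,0)}$. But the mean of $H_{12}^-$ over this torus is $\la\tilde w\ra$, a contradiction.
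\end{proof}

From now on $W$ is given by Proposition~\ref{lower}, and
$$\gamma_i=\gamma_i(W),\qquad V_E=V+W+e(W)+E.$$
For real $E$ this is a real trigonometric polynomial with $|V_E-V|_r=o(1)$. Write $g(W,E)=g^\Lambda+g^{\rm far}$, where $g^\Lambda$ contains the modes in $\Lambda$. For $0\le y_1<\rho$ and $0\le y_2<\sigma$ put
$$\zeta(y)=\max\{e^{-q_1(\rho-y_1)},\,e^{-q_2(\sigma-y_2)}\},\qquad h(y)=\min\{\rho-y_1,\sigma-y_2\}.$$
By Lemma~\ref{NF}, for real $E$ we have on $\T_y$
\begin{equation}\label{expand}
\begin{gathered}
g^\Lambda=O(|E|+\zeta),\qquad|g^{\rm far}|\le e^{-h(y)\delta^{-1/2}},\\
g_{21}^\Lambda=\la g_{21}\ra+\sum_{i=1,2}(\gamma_iz_i+\bar\gamma_iz_i^{-1})+O(|E|\zeta+\zeta^2),\qquad\la g_{21}\ra=O(|E|).
\end{gathered}
\end{equation}

\subsection{Loss of analyticity}

\begin{proof}[Proof of Proposition \ref{loss}]
Put $\rho_+=\rho-2\beta-\kappa$.

\smallskip\noindent{\bf Step 1.} Property (a).
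At $E=0$ all modes of $g$ have $|k_1|+|k_2|\ge N$. Hence $\|g\|_{\rho-2\beta-\kappa/4,\om^0}\le\delta^2e^{-\kappa N/4}$. The first column of (\ref{conj}) shows that $v=K_{11}$ satisfies
$$\partial^2v=(V_0-f)v,\qquad f=\big((Kg)_{21}+\partial(Kg)_{11}\big)/v .$$
So $\|f\|_{\rho-2\beta-\kappa/2,\om^0}=O(\delta^2e^{-\kappa N/4})$. This is $o(\gamma^2)$ for the Diophantine constant $\gamma=c\delta N^{-2}$ of $\om^+$. Lemma~\ref{newton}, with $h=\kappa/4$, gives a real $E=o(\delta^2)$ such that $V^+=V_E$ has property (a) for $\om^+$ and $\rho_+$. We keep this value of $E$.

\smallskip\noindent{\bf Step 2.} Hyperbolicity on a torus where both phases are complex.
Conjugate by ${\rm diag}(1,\delta)$ and take $\delta t$ as the new time. Then $E_{12}+g^\Lambda$ becomes
$$\CG=\begin{pmatrix}g^\Lambda_{11}/\delta&1+g^\Lambda_{12}\\g^\Lambda_{21}/\delta^2&-g^\Lambda_{11}/\delta\end{pmatrix}.$$
This is a holomorphic function of $x=(\la k^{(1)},\theta\ra,\la k^{(2)},\theta\ra)$, and $x$ moves with frequency $\eta$. Take $a_1,a_2$ from Lemma~\ref{model}, and define $y^*$ by $|\gamma_i|e^{q_iy_i^*}=a_i\delta^2$. By Proposition~\ref{lower},
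$$\zeta(y^*)=O(\delta^2\vartheta),\qquad\rho-2\beta-o(1)\le y_1^*\le\rho-2\beta+3M\kappa+o(1),\qquad0<y_2^*<\sigma .$$
On $\T_{y^*}$ we also have $|\bar\gamma_iz_i^{-1}|\le e^{-\rho N}\le\delta^4$. By (\ref{expand}), $\CG$ differs there by $o(1)$ from a real translate of the system in Lemma~\ref{model}. As $\eta\to(1,-\mu)$, the system $(\eta,\CG)$ is UH on this torus, with constants independent of $N$.

\smallskip\noindent{\bf Step 3.} Transport in imaginary time.
The translation $x\mapsto x-\ii\tau\eta$ adds $\tau\eta_i/q_i$ to $y_i$. Starting at $y^*$, we reach $y_2=0$ at $\tau_0=q_2y_2^*/|\eta_2|=O(N)$. Since $\mu\ge3\sigma/\kappa$, the end point is $(y,0)$ with $y_1^*\le y\le y_1^*+\kappa$. Along the way $\zeta=O(\delta^2\vartheta e^{\kappa N})$, so $|\CG|\le\delta^{-1/4}$.

The fundamental solution of $\dot\xi=\CG(x+t\eta)\xi$ at time $-\ii\tau_0$ conjugates the systems $(\eta,\CG)$ on the two end tori, because the flows in real and imaginary time commute. This conjugation and its inverse are bounded by $\exp O(N\delta^{-1/4})$. On $\T_{(y,0)}$ we have $|g^{\rm far}|\le\exp(-\beta\delta^{-1/2})$, since $y\le\rho-\beta$. So $g^{\rm far}$ is still $o(1)$ after the rescaling and the conjugation. By the roughness theorem, $(\om^+,S_{V^+})$ is UH on $\T_{(y,0)}$. Finally $0<y\le\rho_++4M\kappa$, which is property (b).
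\end{proof}

\subsection{Non-uniform hyperbolicity}

\begin{proof}[Proof of Proposition \ref{last}]
Now $\delta^2=e^{-1.1\rho N}$ and $\vartheta\le e^{0.02\rho N}$. Put $\delta_1=\delta\eta_1$ and $\lambda=|\gamma_1|^{1/2}/\delta_1$. Then
$$\tfrac12e^{0.08\rho N}\le\lambda^2\le2e^{0.1\rho N}.$$
For $\CE_0\in[-\frac14,\frac54]$, Lemma~\ref{NF}(2),(3) give a real $E=O(e^{-\rho N})$, continuous in $\CE_0$, such that $\la g_{21}\ra=\delta_1^2(2\lambda^2-\lambda\CE_0)$. Define $y'$ and $y''$ by
$$|\gamma_2|e^{q_2y'}=\tfrac32\lambda\delta_1^2,\qquad|\gamma_2|e^{q_2y''}=\lambda^{3/2}\delta_1^2 .$$
Then $0<y'<y''\le\sigma-\rho/3$ and $y''-y'\ge\rho/200$. For $0\le y\le y''$ we have $\zeta(0,y)\le\vartheta e^{-\rho N}$, and $|\bar\gamma_2z_2^{-1}|\le e^{-2\rho N}$ on $\T_{(0,y)}$.

On these tori, conjugate $S_{V_E}$ by $K\,{\rm diag}(1,\delta_1)$, and use $t=\la k^{(1)},\theta\ra+\arg\gamma_1+\pi$ as the time along an orbit. Then $\gamma_1z_1+\bar\gamma_1z_1^{-1}=-2\lambda^2\delta_1^2\cos t$. By (\ref{expand}), we obtain (\ref{W}) with
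$$\CE=\CE_0-\frac{\gamma_2z_2}{\lambda\delta_1^2},\qquad F=O\big(\vartheta e^{-\rho N}/\delta+\vartheta^2e^{-2\rho N}/\delta^2\big)=O(\lambda^{-8}).$$
Let $\tilde\om$ be rationally independent and close enough to $\om^+$, depending on $N$. For $\tilde\om$, the same conjugation still gives (\ref{W}), with $F=O(\lambda^{-8})$.

Let $L(y)$ be the Lyapunov exponent on $\T_{(0,y)}$, for the frequency $\tilde\om$ and the time $t$. It is convex in $y$, being a limit of torus averages of plurisubharmonic functions. At $y''$, Lemma~\ref{weber}(i) applies. At $y'$, the function $\CE$ moves with bounded speed on the circle $|\CE-\CE_0|=3/2$. These circles avoid $1,3,5,\dots$, so Lemma~\ref{weber}(ii) applies. By convexity, uniformly in $\CE_0$,
$$L(0)\ge\frac{y''L(y')-y'L(y'')}{y''-y'}\ge\Big(\frac4\pi-o(1)\Big)\lambda>0 .$$

On the real torus the conjugated system is real, and $\gamma_2z_2/\delta_1^2=O(\lambda^{-8})$ can be included in $F$. Its rotation number is continuous in $\CE_0$. When the system is UH, the rotation number belongs to a fixed countable set, namely $\frac12\la\Z^3,\tilde\om\ra$ in the original time \cite{JM}. By Lemma~\ref{weber}(iii) it is not constant. So for some $\CE_0$ the system is not UH, and we take $\tilde V=V_E$.
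\end{proof}

\subsection{Proof of Theorem \ref{thm4}}\label{sec56}

Let $\om=(\alpha_1,\alpha_2,1)$ be Diophantine, and let $r\ge1$, $\varepsilon>0$. Since $\phi'(0)=0$, we can choose $\beta<r/2$ so that
$$(r/\beta+1)\,\phi(6\beta)<\varepsilon/2 .$$
Put $M=800r/\beta$ and $\kappa_0=(4M)^{-r/\beta}\beta/(200M)$. The pair $(\om,0)$ has type $(2r,\kappa_0)$. Apply Proposition~\ref{loss} as long as $\rho\ge4\beta$. Each step lowers $\rho$ by an amount between $2\beta$ and $3\beta$. So there are at most $r/\beta$ steps, $200M\kappa\le\beta$ holds throughout, and we stop with $\beta\le\rho<4\beta$. Then (\ref{param}) holds with $\frac{11}{20}\rho\in[\beta/2,3\beta]$ in place of $\beta$, and we apply Proposition~\ref{last}.

With small enough tolerances in these finitely many steps, we obtain a Diophantine $\om^\sharp$ such that
$$|\om^\sharp-\om|<\varepsilon,\qquad\CB_\phi(\om^\sharp)<\CB_\phi(\om)+\varepsilon .$$
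Moreover, assertion (1) holds, for this $r$ and $\varepsilon$, at every rationally independent frequency in a neighbourhood of $\om^\sharp$.

Repeat this with $r=1,2,\dots$ and $\varepsilon\le2^{-r}$, each time starting from the last $\om^\sharp$ and from $V=0$. We can choose nested closed neighbourhoods which shrink to a point $\om^\infty$, as close as we like to the initial frequency. Each $b_j$ is continuous with values in $[0,\infty]$, so $\CB_\phi(\om^\infty)<\infty$ by Fatou's lemma. In particular $\om^\infty$ is rationally independent, and it satisfies (1) for all $r$ and $\varepsilon$.

Both properties are preserved by scaling and by signed permutations of the coordinates. So such frequencies are dense in $\R^3$. For $d>3$, append $d-3$ further coordinates. For almost every choice of them, there is $\gamma>0$ such that all divisors involving these coordinates are at least $\gamma|k|^{-d-1}$. Then $\CB_\phi$ stays finite, and the same potentials prove (1).

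To prove (2), choose $k$ with $|\la k,\om\ra-\nu_1|<\varepsilon/2$, and put $R(\theta)=e^{\la k,\theta\ra J}$. For $a>0$, the system $S_V$ is conjugated to
$$\nu_1J+P:=\la k,\om\ra J+R\begin{pmatrix}0&a\\V/a&0\end{pmatrix}R^{-1}.$$
Choose first $a$ small, and then $V$ small as in (1). Then $|P|_r<\varepsilon$, the exponent $L$ is positive, and the system is not UH.

Suppose that it were almost reducible, and let $\tilde A$ be a limit point of the constants $\tilde A_j$. If $\tilde A$ is hyperbolic, the system is UH by the roughness theorem. Otherwise the same theorem, applied to $\tilde A-c$ for every $c>0$, gives $L=0$. Both are impossible. Finally, after a translation of $P$ we have $t^{-1}\ln\|\Phi(t,0)\|\to L$, and Lemma~\ref{meta} gives the exponential growth. \qed

\appendix

\section{Proof of Lemma \ref{newton}}

Put $e_0=-\la fv^2\ra/\la v^2\ra$, so that $|e_0|\le\|f\|_0$. Solve $\partial_\om\varphi=(f+e_0)v^2$, choosing the additive constant so that $\la\varphi v^{-2}\ra=0$. Then solve $\partial_\om\chi=\varphi v^{-2}$ with $\la\chi\ra=0$. For $0<h'\le h$,
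$$\|\chi\|_{\rho-h',\bar\om}\le C\gamma^{-2}(h')^{-2\tau}\|f\|_{\rho,\bar\om}.$$
The function $v_1=v(1+\chi)$ satisfies
$$\partial_\om^2v_1=(V-f)v_1+v^{-1}\partial_\om(v^2\partial_\om\chi)=(V+e_0-f_1)v_1,\qquad f_1=\frac{(f+e_0)\chi}{1+\chi}.$$
Iterate, with the loss $h'=2^{-j-1}h$ at step $j$. Let $\epsilon_j$ be the norm of the $j$-th error divided by $\gamma^2$. As long as the norms of $v_j^{\pm1}$ are at most $2C_0$, the $j$-th correction $\chi$ has norm at most $C4^{\tau j}\epsilon_j$, and $\epsilon_{j+1}\le C4^{\tau j}\epsilon_j^2$. If $\epsilon_0$ is small, induction gives $\epsilon_j\le(2\cdot4^\tau)^{-j}\epsilon_0$ together with the bound on $v_j^{\pm1}$. The limits $u=\lim v_j$ and $e=\sum e_j$ have the required properties. \qed

\section{Proof of Lemmas \ref{model} and \ref{weber}}

\begin{proof}[Proof of Lemma \ref{model}]
Let $\Delta(a,b)$ be the trace of the monodromy of
$$v''=(ae^{\ii t}+be^{-\ii\mu t})v$$
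over the period $2\pi$. It is entire, and it is invariant under $(a,b)\mapsto(ae^{\ii\tau},be^{-\ii\mu\tau})$. So $\Delta(a,b)=h(a^\mu b)$ with $h$ entire. We have $|\Delta|\le2\exp(2\pi\sqrt{|a|+|b|})$. Taking $|a|=|b|$ shows that $h$ has order at most $1/(2\mu+2)<1/2$.

We check that $h$ is not constant. For $b=0$ there is the periodic solution $v_0=\sum_{j\ge0}(-ae^{\ii t})^j/(j!)^2$. For small $a$, the upper right entry of the monodromy based at $t$ is $v_0(t)^2\int_0^{2\pi}v_0^{-2}=2\pi v_0(t)^2$. By variation of constants,
$$\partial_b\Delta(a,0)=2\pi\int_0^{2\pi}v_0(t)^2e^{-\ii\mu t}\,dt=4\pi^2(-a)^\mu\sum_{j=0}^\mu\frac1{(j!\,(\mu-j)!)^2}.$$
So $h'(0)\ne0$.

By Wiman's theorem \cite[Chapter~3]{Bo}, a non-constant entire function of order less than $1/2$ has unbounded minimum modulus. Choose $a_1,a_2>0$ so that $|h|>2$ on the circle of radius $a_1^\mu a_2$. Every orbit in $\T^2$ is $2\pi$-periodic and has a hyperbolic monodromy. By compactness, the system is UH.
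\end{proof}

\begin{proof}[Proof of Lemma \ref{weber}]
(i) Let $p_\epsilon=\sqrt{p^2+\epsilon^2}$. In the variables $(\lambda p_\epsilon\xi_1,\xi_2)$, the matrix of the system has norm at most $\lambda p_\epsilon+O_\epsilon(\lambda^{1/2})$. The mean of $p_\epsilon$ is at most $4/\pi+\epsilon$, and $\epsilon>0$ is arbitrary.

\smallskip
(ii) Use the time $\tau=\sqrt\lambda\,t$ and the variables $(\xi_1,\xi_2/\sqrt\lambda)$. The matrix becomes $S_{a^2-\CE}+O(\lambda^{-2})$, where $a(\tau)=\sqrt\lambda\,p(\tau/\sqrt\lambda)$ and $|a'|\le1$. On a bounded $\tau$-interval around a zero of $a$, taken as the origin, the system is uniformly $o(1)$-close to Weber's equation
\begin{equation}\label{Web}
v''=(\tau^2-\CE)v,\qquad\CE\text{ constant}.
\end{equation}
The slope $m=\xi_2/(\sqrt\lambda\,\xi_1)$ satisfies $m'=a^2-\CE-m^2+O(\lambda^{-2})(1+|m|^2)$. So for $|m-a|\le1$,
$$(m-a)'=-2a(m-a)+O(1).$$
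Hence there is $a_0\geq2$ such that the discs $|m-a|\le1$ and $|m-a|\le\frac12$ are forward invariant wherever $a\ge a_0$. The same holds for (\ref{Web}), with $a=|\tau|$.

We claim that there are $\tau_1,\tau_2\ge2a_0$ such that, for all $\CE$ in the given compact set, the flow of (\ref{Web}) from $-\tau_1$ to $\tau_2$ maps the disc $|m-\tau_1|\le1$ into the disc $|m-\tau_2|\le3/4$.

Two slopes of (\ref{Web}) satisfy $(m_1-m_2)'=-(m_1+m_2)(m_1-m_2)$. So, as $\tau_1\to\infty$, the image of the first disc at time $-a_0$ shrinks uniformly to a point. This point is the slope $m_-$ of the solution that decays at $-\infty$. The solution that decays at $+\infty$ has slope $m_+(\tau)=-m_-(-\tau)$, and $|m_++\tau|\le1$ for $\tau\ge a_0$. The eigenvalues of $-\partial_\tau^2+\tau^2$ are $1,3,5,\dots$, so $m_-(a_0)\ne m_+(a_0)$ on the Riemann sphere. By compactness, we can fix $\tau_1$ such that the image of the disc at time $a_0$ stays uniformly away from $m_+(a_0)$.

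Let $m_*$ be the slope with $m_*(a_0)=a_0$. Then $|m_*-\tau|\le1/2$ for $\tau\ge a_0$. The ratio $(m-m_*)/(m-m_+)$ is uniformly bounded at time $a_0$. Its logarithmic derivative is $m_+-m_*$, whose real part is at most $2-2\tau$. So $m-m_*\to0$ uniformly, and the claim follows.

For large $\lambda$, the true system therefore carries the disc $|m-a|\le1$ into the corresponding disc across each window $[-\tau_1,\tau_2]$. So some solution satisfies $|m-a|\le1$ at all later times outside the windows. There $(\ln|\xi_1|)'\ge a-2$. Across a window, $\ln|\xi_1|$ changes by $O(1)$. The gain over one period is at least
$$\lambda\int_0^{2\pi}p(t)\,dt-O(\sqrt\lambda)=8\lambda-O(\sqrt\lambda).$$

\smallskip
(iii) Use the same variables. If $\CE\equiv-1/4$, both off-diagonal entries of the matrix are positive. The positive quadrant is then invariant, and solutions do not rotate. If $\CE\equiv5/4$, then $\CE$ exceeds the lowest eigenvalue $1$, so (\ref{Web}) has a real solution with two zeros. For large $\lambda$, some solution of the true system therefore makes half a turn in a bounded window around each zero of $a$. The upper right entry of the matrix is positive, so the line $\xi_1=0$ is always crossed in the same direction. Hence every non-zero real solution crosses it at least once in each period.
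\end{proof}

\end{document}
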